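\documentclass[12pt,leqno]{article}

\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcounter{para}[subsection]
\renewcommand{\thepara}{\thesubsection.\arabic{para}}
\newcommand{\para}[1]{\par\bigskip\refstepcounter{para}\noindent\textbf{(\thepara)\ #1}\ \ }
\numberwithin{equation}{para}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\rG}{\mathrm{G}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\dd}{\,\mathrm{d}}

\allowdisplaybreaks

\begin{document}

\title{Selmer Groups and Rational Points\\ of Hyperelliptic Curves\\ Ordered by the Naive Height}
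\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper the curves $y^2=f(x)$, with $f$ a monic integer polynomial of degree $n\geq5$, are ordered by the largest absolute value of a coefficient of $f$. The average size of the $2$-Selmer group of the Jacobian is shown to be at most $3$ for odd $n$ and at most $6$ for even $n$. It follows that in this ordering the average rank is bounded, and that most curves of large odd degree have exactly one rational point.
\end{abstract}

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The classical descent inequality
\[
2^{\,\mathrm{rank}\,J(\Q)}\ \leq\ \#\Sel_2(J)
\]
bounds the average rank in a family of abelian varieties as soon as the right hand side can be averaged. Such an average refers to an ordering of the family, and the known methods depend heavily on which ordering is chosen.

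In \cite{BS} Bhargava and Shankar proved that the $2$-Selmer group of the elliptic curve $y^2=x^3+Ax+B$ has average size $3$ when the curves are ordered by $\max(4|A|^3,27B^2)$. Their method was extended to the Jacobians $J_f$ of the curves
\[
C_f:\quad y^2=f(x)=x^n+a_1x^{n-1}+\dots+a_n
\]
by Bhargava and Gross \cite{BG} for odd $n$ and by Shankar and Wang \cite{SW} for even $n$, with averages $3$ and $6$ respectively. See \cite{BSW} for global fields. Poonen and Stoll \cite{PS} deduced from \cite{BG} that most curves of large odd degree have no rational point other than $\infty$. All of these results use the weighted height $\max_i|a_i|^{1/i}$.

They give no information on the ordering by the \emph{naive height} $\max_i|a_i|$. There are about $(2H)^n$ polynomials of naive height at most $H$. They have density zero among the polynomials of weighted height at most $H$. They also have density zero among the binary forms of height at most $H$, for which the relevant orbits were counted by Bhargava \cite{Bh} and by Ho, Shankar and Varma \cite{HSV}. In the representation used in \cite{BG} the naive height cuts out a curved region of bounded thickness, where the error term of Davenport's lemma is as large as the volume.

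Recently Janbazi \cite{Jan} overcame a difficulty of this kind in genus one, and bounded the average size of the $2$-Selmer group by $3$ for the ordering by $\max(|A|,|B|)$. Thin families of cubic polynomials with coefficients of equal size were studied by Shankar, Siad and Swaminathan \cite{SSS}, and Tang \cite{Tang} has extended their estimates for symmetric matrices of fixed determinant to higher rank. In genus at least two the average rank does not seem to have been known to be bounded for the naive height.

This paper treats every genus $g=\lfloor (n-1)/2\rfloor\geq2$:

\paragraph*{Proposition \ref{average}}
\emph{Let $n\geq5$, and order the separable monic integer polynomials $f$ of degree $n$ by the naive height. Then the average size of $\Sel_2(J_f)$ is at most $3$ if $n$ is odd and at most $6$ if $n$ is even. The average rank of $J_f(\Q)$ is at most $3/2$ and $5/2$ respectively. The same bounds hold in every congruence class.}

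\paragraph*{Proposition \ref{points}}
\emph{Let $n=2g+1\geq5$. In the same ordering, the polynomials with $C_f(\Q)=\{\infty\}$ have lower density at least $1-(12g+20)2^{-g}$. Their lower density is positive for every $g\geq3$.}

\bigskip

Here averages are understood as upper limits. A Selmer element is an orbit of pairs $(A,B)$ of symmetric matrices in which $A$ is a fixed unimodular form. The orbits are counted by integrating a kernel function over $\SO(\Z)\backslash\SL_n(\R)$, where $\SO$ is the special orthogonal group of $A$. On this larger quotient $B$ ranges over a convex set, and the Poisson summation formula produces the main term. The averaging method is that of \cite{BS}, and the idea of slicing a space of pairs according to $A$ occurs in \cite{BHS} and \cite{SSS}.

The difficulty lies in the cusp, where more than a factor $H$ has to be saved over the count of all pairs. An inequality for the successive minima shows that the whole factor $H$ is already saved by the measure of the cusp when the lattice has two short vectors. Lattices with only one short vector are handled by the Siegel--Weil formula. No sharp count of unimodular matrices in skewed boxes is needed.

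Only upper bounds are proved. The constants $3$ and $6$ are presumably the true averages, but the lower bounds would require a sieve estimate for square divisors of the discriminant which is not established here. The subfamily $a_1=0$ is also left open.

\tableofcontents

\section{Preliminaries}

\subsection{Notations and definitions}

\para{}
Fix $n\geq5$ and write $n=2g+1$ or $n=2g+2$. Let $\cA$ be the affine space of monic polynomials of degree $n$, with coordinates $(a_1,\dots,a_n)$, and let $\cA_\reg$ be the locus where the discriminant $\Delta$ is nonzero. For $f$ in $\cA_\reg$ denote by $C_f$ the smooth projective model of $y^2=f(x)$ and by $J_f$ its Jacobian. The expressions $f/H$ and $H\Omega$ refer to dilation of the coefficient vector.

Let $V$ be the space of symmetric $n\times n$ matrices, viewed also as bilinear forms. The group $\GL_n$ acts on the right by $B\cdot h=h^{\mathrm T}Bh$. Let $A_0$ be the matrix with ones on the antidiagonal and zeros elsewhere. To $B$ is attached the self-adjoint operator $T=A_0^{-1}B$, whose characteristic polynomial is denoted by $\pi(B)$. Put $V_\reg=\pi^{-1}(\cA_\reg)$.

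\para{}\label{groups}
Let $\SO$ be the special orthogonal group of $A_0$. Let $m$ be the order of its center, so $m=1$ for odd $n$ and $m=2$ for even $n$. Let $\rG\subset\mathrm{PGL}_n$ be the quotient of $\SO$ by its center. It acts on $V$ by conjugating $T$, and on $\SO$ this is the previous action. Put
\[
\Gamma=\SO(\Z),\qquad \rG(\Z)=\rG(\Q)\cap\mathrm{PGL}_n(\Z),\qquad \rK_p=\rG(\Q_p)\cap\mathrm{PGL}_n(\Z_p).
\]

The spaces $V(\Q_v)$ and $\cA(\Q_v)$ carry the standard measures in the coordinates $b_{ij}$ ($i\leq j$) and $a_i$. An invariant rational volume form on $\rG$ is fixed, and it defines measures on $\rG(\Q_v)$ and $\SO(\R)$. A Haar measure on $\SL_n(\R)$ is fixed as well. Discrete groups carry the counting measure.

The maps $\Gamma\to\rG(\Z)$ and $\SO(\R)\to\rG(\R)$ have kernel and cokernel of order $m$. For even $n$ both cokernels are generated by the similitude $\mathrm{diag}(1,\dots,1,-1,\dots,-1)$. Hence $\Gamma\backslash\SO(\R)$ and $\rG(\Z)\backslash\rG(\R)$ have the same volume.

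An indefinite unimodular lattice is alone in its genus, so $\rG$ has class number one: the set $\rG(\Q)/\rG(\Z)$ is the restricted product of the sets $\rG(\Q_p)/\rK_p$. The Tamagawa number of $\rG$ is $2m$ by \cite{Lan}. Therefore
\begin{equation}\label{tamagawa}
\Vol(\Gamma\backslash\SO(\R))\prod_p\Vol(\rK_p)=2m .
\end{equation}

\subsection{Selmer elements as orbits}

\para{Definition}
An element $B$ of $V_\reg(\Q)$ is \emph{distinguished} if there is a subspace $X\subset\Q^n$ of dimension $g$ such that
\begin{itemize}
\item for odd $n$, both $A_0$ and $B$ vanish on $X\times X$;
\item for even $n$, the subspace $X+TX$ has dimension $g+1$ and is totally isotropic for $A_0$.
\end{itemize}
The other elements of $V_\reg(\Q)$ are called \emph{irreducible}.

\para{Proposition}\label{param}
(Bhargava--Gross, Shankar--Wang)\\
\emph{Let $k$ be $\Q$ or a completion $\Q_v$, and let $f$ be in $\cA_\reg(k)$.}
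\begin{enumerate}
\item[(i)] \emph{The fiber $\pi^{-1}(f)$ is one geometric $\rG$-orbit with stabilizer $J_f[2]$, and its $\rG(k)$-orbits inject into $H^1(k,J_f[2])$. Every class in $J_f(k)/2J_f(k)$ comes from an orbit. These orbits are called soluble.}
\item[(ii)] \emph{If $k=\Q$, the orbits which are soluble at every place are in bijection with $\Sel_2(J_f)$. At most $m$ orbits are distinguished. For odd $n$ the distinguished orbit corresponds to zero.}
\item[(iii)] \emph{The soluble elements form an open and closed subset of $V_\reg(\Q_v)$.}
\item[(iv)] \emph{There is an integer $N\geq1$ depending only on $n$ such that, for $f$ in $\cA_\reg(\Q)$ with integer coefficients, every orbit over $f$ which is soluble at every place meets the lattice $\Lambda=N^{-1}V(\Z)$.}
\end{enumerate}

\proof
For odd $n$ see \S\S4--5 and Proposition 8.5 of \cite{BG}. For even $n$ see \S\S1--2 of \cite{SW}. The normalizations $a_1=0$ and $2^{4i}\mid a_i$ used there are achieved by replacing $T$ with $16n(nT+a_1)$. This does not change the curve, because $16n^2$ is a square. Assertion (iii) follows from the description of solubility in these papers as the existence of a point on a Fano variety of isotropic subspaces, since these varieties form a smooth proper family over $V_\reg$.
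\qed

\medskip
The set of separable $f$ with coefficients in a ring $R$ will be denoted by $\cA_\reg(R)$.

\para{Lemma}\label{integration}
(Integration formula)\\
\emph{There exists $c$ in $\Q^\times$ such that for every place $v$ and every measurable $\varphi\geq0$}
\[
\int_{V(\Q_v)}\varphi(B)\dd B=|c|_v\int_{\cA(\Q_v)}\frac1{\#J_f[2](\Q_v)}\sum_{B}\int_{\rG(\Q_v)}\varphi(B\cdot\gamma)\dd\gamma\dd f,
\]
\emph{where $B$ runs over representatives of the $\rG(\Q_v)$-orbits above $f$. Moreover}
\begin{equation}\label{euler}
\#\big(J_f(\Q_v)/2J_f(\Q_v)\big)=|2|_v^{-g}\,\#J_f[2](\Q_v).
\end{equation}

\proof
Compare \S10 of \cite{BG}. The form $\mathrm dB/\mathrm df$ on a regular fiber is invariant, so its pullback to $\rG$ is $c(f)\,\mathrm d\gamma$, where $c(f)$ is a unit on $\cA_\reg$ defined over $\Q$. As $\Delta$ is irreducible, $c(f)$ is a constant times a power of $\Delta$. Under scaling of $B$ both $\mathrm dB$ and $\mathrm df$ are homogeneous of degree $n(n+1)/2$, so $c(f)$ is constant.

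The compact group $J_f(\Q_v)$ has a subgroup of finite index isomorphic to $\Z_p^g$ or $(\R/\Z)^g$, which gives \eqref{euler}.
\qed

\para{Definition}\label{conditions}
A \emph{local condition} at $p$ is a closed $\rG(\Q_p)$-stable subset $U_p$ of $V_\reg(\Q_p)$ consisting of soluble elements $B$ with $\pi(B)$ in $\cA(\Z_p)$. Its \emph{mass} is
\[
\mu(U_p)=\int_{\cA(\Z_p)}\frac{\#\{\text{orbits in $U_p$ above $f$}\}}{\#\big(J_f(\Q_p)/2J_f(\Q_p)\big)}\dd f .
\]
The set of all such $B$ is a local condition of mass one, called \emph{trivial}.

Let $U=(U_p)$ be a collection of local conditions, almost all trivial. For $f$ in $\cA_\reg(\Z)$ let $s_U(f)$ be the number of irreducible $\rG(\Q)$-orbits above $f$ which are soluble over $\R$ and lie in every $U_p$.

\section{The kernel function}

In this chapter the sum of $s_U(f)$ over a dilate $H\Omega$ is majorized by the integral of a kernel function. The collection $U$ and a compact set $\Omega\subset\R^n$ are fixed, and $H\geq2$ is a large parameter. Implied constants may depend on the auxiliary choices made below, but never on $H$ or on the variable $h$.

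\subsection{The test functions}

\para{Definition}
For a pair $(A,B)$ in $V(\R)^2$ let $\Delta(A,B)$ be the discriminant of the binary form
\[
F_{A,B}(x,y)=\det(xA-yB)/\det A_0 .
\]
For $h$ in $\SL_n(\R)$ and $B$ in $V(\R)$ put
\[
A_h=H^{-1/n}A_0\cdot h,\qquad B_h=H^{-1/n}B\cdot h .
\]
The form $F_{A_h,B_h}$ has leading coefficient $1/H$, and its other coefficients are those of $\pi(B)/H$. The measures are related by $\mathrm dB=H^{(n+1)/2}\,\mathrm dB_h$.

\para{Lemma}\label{bounded}
\emph{If $\Delta(A,B)\neq0$ and the coefficients of $F_{A,B}$ are bounded by $r$, then the $\SL_n(\R)$-orbit of $(A,B)$ contains a pair with entries $O_r(1)$.}

\proof
Since the discriminant is nonzero, $\R^n$ is a direct sum of lines and planes which are orthogonal for both forms. On each summand the pair is $(\mathrm{Re}\,\alpha z^2,\mathrm{Re}\,\beta z^2)$ in a real or complex coordinate $z$, and rescaling $z$ makes $|\alpha|^2+|\beta|^2=1$. Thus $(A,B)=(A',B')\cdot h'$ with $h'$ in $\GL_n(\R)$, where $(A',B')$ is bounded and $\pm F_{A',B'}$ is a product of $n$ complex linear forms of norm one.

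By compactness the norm of such a product is bounded below, so $(\det h')^2\ll r$. The pair $(A',B')\cdot\mathrm{diag}(\det h',1,\dots,1)$ has the required property.
\qed

\para{Definition}\label{arch}
Choose a smooth compactly supported function $\chi\geq0$ on $\R^n$ with $\chi\geq1$ on $\Omega$. By Lemma \ref{bounded} there is a smooth compactly supported $\Psi\geq0$ on $V(\R)^2$ whose orbital integral
\[
I(A,B)=\int_{\SL_n(\R)}\Psi(A\cdot h,B\cdot h)\dd h
\]
is at least $1$ whenever $\Delta(A,B)\neq0$, $|\det A|\leq1$, and the vector of the last $n$ coefficients of $F_{A,B}$ lies in the support of $\chi$. On the affine variety $\Delta\neq0$ all stabilizers are finite, so the action is proper (Corollary 2.5 of \cite{MFK}) and $I$ is smooth there.

Choose a smooth $\kappa:\R\to[0,1]$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and choose $\epsilon>0$. Put $\kappa_\epsilon=\kappa(\Delta(A_h,B_h)/\epsilon)$, which does not depend on $h$. Let $\mathbb I_{\rm sol}$ be the characteristic function of the soluble elements of $V_\reg(\R)$. Define $\Phi=\Phi'+\Phi''$ by
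\begin{align*}
\Phi'(B,h)&=(1-\kappa_\epsilon)\,\chi(\pi(B)/H)\,\mathbb I_{\rm sol}(B)\,\frac{\Psi(A_h,B_h)}{I(A_h,B_h)},\\
\Phi''(B,h)&=\kappa_\epsilon\,\Psi(A_h,B_h),
\end{align*}
where $\Phi'$ is zero whenever one of its first three factors is.

\para{Remark}\label{properties}
For $\gamma$ in $\SO(\R)$ the identity $\Phi(B\cdot\gamma,h)=\Phi(B,\gamma h)$ holds, and likewise for $\Phi'$ and $\Phi''$. By construction
\begin{align}
\int_{\SL_n(\R)}\Phi(B,h)\dd h&\geq1\quad\text{if $B$ is soluble and $\pi(B)\in H\Omega$},\label{lower}\\
\int_{\SL_n(\R)}\Phi'(B,h)\dd h&\leq\chi(\pi(B)/H)\,\mathbb I_{\rm sol}(B).\label{upper}
\end{align}

On the support of $\Phi$ the matrices $A_h$ and $B_h$ are bounded. As a function of $B_h$, the function $\Phi$ is smooth, and each derivative is bounded uniformly in $h$ and $H$. Indeed $\mathbb I_{\rm sol}$ is locally constant off the discriminant locus, near which $1-\kappa_\epsilon$ vanishes, and the other factors are fixed functions of the pair $(A_h,B_h)$.

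\para{Definition}\label{weights}
Choose a finite set $S$ of primes which contains the divisors of $2N$, the primes with $|c|_p\neq1$, and the primes where $U_p$ is not trivial. Put $\Lambda_p=\Lambda\otimes\Z_p$. For $p$ in $S$ define a function $\omega_p$ on $\Lambda_p$ by
\[
\omega_p(B)=\begin{cases}
1/\#\{\gamma\in\rG(\Q_p)/\rK_p:\ B\cdot\gamma\in\Lambda_p\}&\text{if }B\in U_p,\\
1&\text{if }\Delta(\pi(B))=0,\\
0&\text{otherwise.}
\end{cases}
\]
The denominator is finite because a regular orbit is closed and has finite stabilizer. The function $\omega_p$ is upper semicontinuous, because $U_p$ is closed in $V_\reg(\Q_p)$ and each condition $B\cdot\gamma\in\Lambda_p$ is open. Its orbital integrals are at most $\Vol(\rK_p)$ on $U_p$ and vanish on the other regular orbits.

Let $w_p(B)$ be the maximum of $\omega_p$ on $B+p^k\Lambda_p$. This is $\rK_p$-invariant and decreases to $\omega_p$ as $k$ grows. By Lemma \ref{integration}, the exponent $k$ may be fixed so that
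\begin{equation}\label{pmass}
\int w_p(B)\dd B\leq|c|_p\,|2|_p^{-g}\,\Vol(\rK_p)\,\mu(U_p)+\epsilon .
\end{equation}
For $p$ outside $S$ put $w_p=1$ on $\Lambda_p$. Extend each $w_p$ by zero, and let $w=\prod_pw_p$. This is a periodic function on $\Lambda$.

\subsection{The averaging inequality}

\para{Definition}
Define the \emph{kernel function} on $\Gamma\backslash\SL_n(\R)$ by
\[
\Theta(h)=\sum_{\substack{B\in\Lambda\\ \text{irreducible}}}w(B)\,\Phi(B,h).
\]

\para{Proposition}\label{unfold}
\emph{For every $H\geq2$}
\[
\sum_{f\in\cA_\reg(\Z)\cap H\Omega}\frac{s_U(f)}{\#J_f[2](\Q)}\ \leq\ \int_{\Gamma\backslash\SL_n(\R)}\Theta(h)\dd h .
\]

\proof
Consider an orbit counted by $s_U(f)$. By Proposition \ref{param} it has a representative $B$ in $\Lambda$. Since the class number is one,
\[
\sum_{\gamma\in\rG(\Q)/\rG(\Z)}w(B\cdot\gamma)=\prod_p\ \sum_{\gamma\in\rG(\Q_p)/\rK_p}w_p(B\cdot\gamma)\geq1 .
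\]
Let $\overline\Gamma$ be the image of $\Gamma$ in $\rG(\Z)$. The contribution of the orbit to the integral, multiplied by the order $\#J_f[2](\Q)$ of the stabilizer, is
\begin{multline*}
\int_{\Gamma\backslash\SL_n(\R)}\sum_{\gamma\in\rG(\Q)}w(B\cdot\gamma)\Phi(B\cdot\gamma,h)\dd h\\
=\frac1m\sum_{\gamma\in\rG(\Q)/\overline\Gamma}w(B\cdot\gamma)\int_{\SL_n(\R)}\Phi(B\cdot\gamma,h)\dd h .
\end{multline*}
This is at least $1$ by \eqref{lower}, because $\overline\Gamma$ has index $m$ in $\rG(\Z)$.
\qed

\para{Definition}
Fix a closed ball in $V(\R)$ containing the first projection of the support of $\Psi$. Let $Y$ be the set of $h$ in $\SO(\R)\backslash\SL_n(\R)$ for which $A_h$ lies in this ball. The kernel is supported above $Y$. Denote the eigenvalues of $A_h$ by $\alpha_1,\dots,\alpha_n$, with $|\alpha_1|\geq\dots\geq|\alpha_n|$.

\para{Lemma}\label{measure}
\emph{The image of the invariant measure on $Y$ under $h\mapsto(\alpha_1,\dots,\alpha_{n-1})$ is supported in a fixed bounded set, and is at most a constant times}
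\[
H^{(n-1)/2}\prod_{i=1}^{n-1}|\alpha_i|^{n-1-i}\dd\alpha_i .
\]
\emph{In particular $\int_Y(1+|\alpha_3|^{-1})\dd h\ll H^{(n-1)/2}$.}

\proof
The map $h\mapsto A_0\cdot h$ identifies $\SO(\R)\backslash\SL_n(\R)$ with an open subset of the hypersurface $\det A=\det A_0$, and the invariant measure with a multiple of $|\mathrm dA/\mathrm d\det A|$. This form is homogeneous of degree $n(n-1)/2$. In the variable $A=A_h$ the measure is therefore a multiple of $H^{(n-1)/2}|\mathrm dA/\mathrm d\det A|$.

The image of $\mathrm dA$ in the space of eigenvalues is a multiple of $\prod_{i<j}|\alpha_i-\alpha_j|\dd\alpha$. Eliminating $\alpha_n$ divides this density by $|\alpha_1\cdots\alpha_{n-1}|$, and $|\alpha_i-\alpha_j|\leq2|\alpha_i|$ for $i<j$. The last assertion holds because the exponent of $|\alpha_3|$ is $n-4\geq1$.
\qed

\section{The contribution of the cusp}

In this chapter the lattices with a short vector are shown to contribute $o(H^n)$ to the integral of the kernel. Throughout, $\eta=1/(8n^2)$.

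\subsection{Reduced bases}

\para{Definition}\label{reduced}
For $h$ in $\SL_n(\R)$ define a Euclidean norm on $\R^n$ by $\|v\|_h=H^{1/(2n)}|h^{-1}v|$. The matrices of the forms $A_0$ and $B$ in the orthonormal coordinates $H^{1/(2n)}h^{-1}v$ are $A_h$ and $B_h$. Let $t_1\leq\dots\leq t_n$ be the successive minima of $\Z^n$ for this norm. By Minkowski's theorem
\begin{equation}\label{minkowski}
t_1t_2\cdots t_n\asymp H^{1/2}.
\end{equation}

A basis $e_1,\dots,e_n$ of $\Z^n$ is \emph{reduced} if the matrix with columns $H^{1/(2n)}h^{-1}e_i/t_i$ lies in a fixed, sufficiently large, compact subset of $\GL_n(\R)$. Reduction theory provides a Siegel set $\mathfrak S$ with $\SL_n(\Z)\mathfrak S=\SL_n(\R)$ on which the standard basis is reduced. The part of $\mathfrak S$ where $r_i\leq t_i<2r_i$ for all $i$ has measure
\begin{equation}\label{siegelset}
O\Big(\prod_{i<j}r_i/r_j\Big).
\end{equation}

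Suppose that $B$ is in $\Lambda$ and $\Phi(B,h)\neq0$. In a reduced basis the Gram matrices $(a_{ij})$ of $A_0$ and $(b_{ij})$ of $B$ have entries in $N^{-1}\Z$ of size $O(t_it_j)$. Hence
\begin{equation}\label{trivial}
\Theta(h)\ll\cN(t),\qquad\text{where}\quad\cN(t)=\prod_{i\leq j}\max(1,t_it_j).
\end{equation}
Moreover there is a constant $c_0>0$ such that
\begin{equation}\label{vanishing}
t_it_j<c_0\quad\Longrightarrow\quad a_{kl}=b_{kl}=0\ \text{ for all }k\leq i,\ l\leq j .
\end{equation}

\para{Lemma}\label{constraints}
\emph{Suppose that $\Theta(h)\neq0$, and fix a reduced basis.}
\begin{enumerate}
\item[(i)] \emph{The inequality $t_it_{n-i}\geq c_0$ holds for $1\leq i<n$. In particular $H^{-1/2}\ll t_1\leq t_n\ll H^{1/2}$.}
\item[(ii)] \emph{If $n$ is odd, then $t_g^2\geq c_0$.}
\item[(iii)] \emph{If $n$ is even and $t_gt_{g+1}<c_0$, then the inverse of $(a_{ij})$ has a nonzero entry in a position $(i,j)$ with $i,j\geq g+2$.}
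\end{enumerate}

\proof
Choose an irreducible $B$ in $\Lambda$ with $\Phi(B,h)\neq0$, and use \eqref{vanishing}. The first two criteria are those of \cite{Bh} and \cite{HSV}.

If $t_it_{n-i}<c_0$ with $i\leq n/2$, then $(xa_{kl}-yb_{kl})$ has a zero block of size $i\times(n-i)$ in its upper left corner. Its determinant is then divisible by the square of the upper right $i\times i$ minor, which contradicts $\Delta\neq0$. Multiplying the inequalities gives $t_1\cdots t_{n-1}\gg1$. Hence $t_n\ll H^{1/2}$ by \eqref{minkowski}, and $t_1\gg1/t_n$.

If $n$ is odd and $t_g^2<c_0$, then the span $X$ of $e_1,\dots,e_g$ shows that $B$ is distinguished.

In case (iii) let $X'=X+\Q e_{g+1}$. Both forms vanish on $X\times X'$, so $X+TX$ lies in the orthogonal complement $X'^\perp$ for $A_0$, which has dimension $g+1$. The subspace $X$ is not stable under $T$, because a self-adjoint operator with distinct eigenvalues has no isotropic eigenvector. So $X+TX=X'^\perp$, and this space is not totally isotropic since $B$ is irreducible. It is spanned by the vectors $e_j^*$ of the dual basis with $j\geq g+2$, and the Gram matrix of the dual basis is the inverse of $(a_{ij})$.
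\qed

\subsection{Lattices with two short vectors}

\para{Lemma}\label{layer}
\emph{Write $s^+=\max(s,0)$. Let $y_1\leq\dots\leq y_n$ be real numbers with $y_i+y_{n-i}\geq0$ for $1\leq i<n$, and with $y_g\geq0$ if $n$ is odd. Then}
\[
2\sum_{i\leq j}(y_i+y_j)^+-\sum_{i<j}(y_j-y_i)\ \leq\ 2n\sum_iy_i+2n\,y_2^++(-y_g-y_{g+1})^+ .
\]

\proof
Since $2s^+=|s|+s$, the left hand side equals
\[
E=\sum_{i<j}\big(|y_i+y_j|-|y_i-y_j|\big)+2\sum_i|y_i|+(n+1)\sum_iy_i .
\]
For $u>0$ let $\varepsilon_i(u)$ be the sign of $y_i$ if $|y_i|>u$, and zero otherwise. Let $P$ and $M$ be the numbers of indices with $\varepsilon_i=1$ and $\varepsilon_i=-1$, and put $D=P-M$. With all integrals taken over $u>0$,
\[
|y_i+y_j|-|y_i-y_j|=2\int\varepsilon_i\varepsilon_j,\qquad \sum_i|y_i|=\int(P+M),\qquad\sum_iy_i=\int D .
\]
As $2\sum_{i<j}\varepsilon_i\varepsilon_j=D^2-(P+M)$ and $P+M=D+2M$, it follows that
\begin{equation}\label{layers}
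E-2n\sum_iy_i=\int_0^\infty\big(2M-D(n-2-D)\big)\dd u .
\end{equation}

Note that $M<n$, since $y_{n-1}\geq0$. If $M>0$, then $y_M<-u$, hence $y_{n-M}>u$. So in this case $P\geq M+1$ and $M\leq g$. There are four cases.
\begin{itemize}
\item $P\geq n-1$. This happens only for $u<y_2$. The pair $(P,M)$ is $(n,0)$, $(n-1,0)$ or $(n-1,1)$, and the integrand is $2n$, $n-1$ or $2$.
\item $P\leq n-2$ and $M=0$. The integrand is $-P(n-2-P)\leq0$.
\item $P\leq n-2$ and $1\leq M\leq g-1$. Then $1\leq D\leq n-3$, so the integrand is at most $2(g-1)-(n-3)\leq0$.
\item $M=g$. Then $y_g<0$, so $n=2g+2$. If $P=g+2$, the integrand is $4-2g\leq0$. If $P=g+1$, it is $1$, and this happens only for $y_{g+1}\leq u<-y_g$.
\end{itemize}
Hence \eqref{layers} is at most $2n\,y_2^++(-y_g-y_{g+1})^+$.
\qed

\para{Proposition}\label{two}
\emph{The integral of $\Theta$ over the region $t_2<H^\eta$ of $\Gamma\backslash\SL_n(\R)$ is $O(H^{n-1/(4n)}(\log H)^n)$.}

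\proof
The integral is at most that of $\sum_{\delta\in\Gamma\backslash\SL_n(\Z)}\Theta(\delta h)$ over the corresponding part of $\mathfrak S$. The points $h$ and $\delta h$ have the same successive minima. The columns of $\delta$ form a reduced basis for $\delta h$, in which $A_0$ has Gram matrix $A=A_0\cdot\delta$. This matrix determines the coset $\Gamma\delta$. If $\Theta(\delta h)\neq0$, then $A$ has integer entries $a_{ij}=O(t_it_j)$ and $\det A=\det A_0$.

Fix a position $(i,j)$ and consider those $A$ for which $(A^{-1})_{ij}\neq0$. The determinant is a polynomial of degree at most two in the variable $a_{ij}=a_{ji}$, and its derivative at such an $A$ is a nonzero multiple of $(A^{-1})_{ij}$. So the other entries leave at most two choices for $a_{ij}$, and the number of these matrices is $O(\cN(t)/(t_it_j))$.

For every $A$ some term in the expansion of $\det A^{-1}$ is nonzero. By \eqref{minkowski} one of its factors $(A^{-1})_{ij}$ has $t_it_j\gg H^{1/n}$. The number of cosets with $\Theta(\delta h)\neq0$ is therefore $O(\cN(t)/L)$ with $L=H^{1/n}$. In case (iii) of Lemma \ref{constraints} the same holds with $L=t_{g+2}^2$, hence also with $L=H^{1/(2n)}t_{g+2}$.

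By \eqref{siegelset} and \eqref{trivial}, a dyadic range of $(t_1,\dots,t_n)$ which meets the support of $\Theta$ contributes at most a constant times
\[
\frac{\cN(t)^2}{L}\prod_{i<j}\frac{t_i}{t_j}\ \ll\ \frac{H^n}{L}\,\max(1,t_2)^{2n}\,\max\Big(1,\frac1{t_gt_{g+1}}\Big).
\]
The inequality is Lemma \ref{layer} for $y_i=\log(t_i/\sqrt{c_0})$, whose hypotheses hold by Lemma \ref{constraints}.

The last factor is bounded unless case (iii) occurs. In that case it is $O(t_{g+2})$, because $t_{g+1}^2\geq c_0$ and $t_gt_{g+2}\geq c_0$. In all cases the contribution is $O(H^{n-1/(2n)+2n\eta})$, and $2n\eta=1/(4n)$. By Lemma \ref{constraints}(i) there are $O((\log H)^n)$ ranges.
\qed

\subsection{Lattices with one short vector}

\para{Proposition}\label{sw}
(Siegel--Weil formula)\\
\emph{Let $\mathrm O$ be the orthogonal group of $A_0$, and give $\mathrm O(\Q)\backslash\mathrm O(\Ad)$ volume one. Let $\psi$ be the standard character of $\Ad/\Q$. Since $n>4$, every Schwartz function $\varphi$ on $\Ad^n$ satisfies}
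\[
\int_{\mathrm O(\Q)\backslash\mathrm O(\Ad)}\ \sum_{v\in\Q^n-\{0\}}\varphi(\gamma^{-1}v)\dd\gamma=\sum_{b\in\Q}\int_{\Ad^n}\varphi(v)\,\psi\big(bA_0(v,v)\big)\dd v .
\]

\proof
See Th\'eor\`eme 5 of \cite{Weil}. The term $\varphi(0)$ has been removed from both sides.
\qed

\para{Lemma}\label{short}
\emph{For $\xi>0$, the set of points of $\Gamma\backslash\SL_n(\R)$ above $Y$ with $t_1\leq\xi$ has measure $O\big(H^{(n-2)/2}(\xi^n+\xi^{n-2})\big)$.}

\proof
Fix $h$ in $\SL_n(\R)$ above $Y$. Apply Proposition \ref{sw} to the product of $\exp(-\pi\|v\|_h^2/\xi^2)$ and the characteristic function of $\widehat\Z^n$.

Let $b=a/q$ in lowest terms. The finite part of the corresponding integral is a normalized Gauss sum of a unimodular form, so its absolute value is at most $(2/q)^{n/2}$. The archimedean part has absolute value
\[
\xi^nH^{-1/2}\prod_{i=1}^n\big(1+4b^2\xi^4\alpha_i^2\big)^{-1/4}\ \ll\ \xi^nH^{-1/2}\big(1+|b|\,\xi^2|\alpha_3|\big)^{-3/2}.
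\]
Since $n\geq5$, the sum over $b$ is at most a constant times
\begin{equation}\label{fiber}
\xi^nH^{-1/2}\sum_{q\geq1}q^{-n/2}\Big(1+\frac q{\xi^2|\alpha_3|}\Big)\ \ll\ H^{-1/2}\Big(\xi^n+\frac{\xi^{n-2}}{|\alpha_3|}\Big).
\end{equation}

On the other side of the formula the integrand is nonnegative, and $\Gamma\backslash\SO(\R)$ is an open subset of $\mathrm O(\Q)\backslash\mathrm O(\Ad)/\mathrm O(\widehat\Z)$. For $\gamma$ in $\SO(\R)$ the norm $\|\gamma^{-1}v\|_h$ equals $\|v\|_{\gamma h}$. So the integrand is at least $e^{-\pi}$ when $\gamma h$ has $t_1\leq\xi$, and the measure of these $\gamma$ is bounded by a constant times \eqref{fiber}. Integrating over $Y$ by Lemma \ref{measure} gives the result.
\qed

\para{Proposition}\label{one}
\emph{The integral of $\Theta$ over the region $t_1<H^\eta\leq t_2$ is $O(H^{n-2\eta})$.}

\proof
If $t_1\geq1$, then $\cN(t)\asymp H^{(n+1)/2}$ by \eqref{minkowski}. By \eqref{trivial} and Lemma \ref{short} this part contributes $O(H^{n-1/2+n\eta})$.

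Now let $\xi/2\leq t_1<\xi$ with $\xi\leq1$, and suppose that $\Theta(h)\neq0$. A product $t_it_j$ with $i\leq j$ can be less than one only if $i=1$. Moreover $t_1t_j\gg\xi$ for $2\leq j\leq n-2$, and $t_1t_j\gg1$ for $j\geq n-1$ by Lemma \ref{constraints}. Therefore
\[
\cN(t)\ll H^{(n+1)/2}\,\xi^{-2}\,\xi^{-(n-3)},
\]
and by Lemma \ref{short} this range contributes $O(H^{n-1/2}\xi^{-1})$. On the other hand
\[
H^{1/2}\gg(t_1t_{n-1})\,t_2^{n-3}\,t_n\gg H^{(n-3)\eta}\,\xi^{-1}.
\]
The sum over dyadic $\xi$ is thus a geometric series of size $O(H^{n-(n-3)\eta})$, and $n-3\geq2$.
\qed

\section{Selmer groups and rational points}

In this chapter the main term is computed by Poisson summation, and the results of the introduction are deduced.

\subsection{The main term}

\para{Lemma}\label{poisson}
\emph{Put $W=\prod_{p\in S}\int w_p(B)\dd B$. If $t_1\geq1$, then}
\[
\sum_{B\in\Lambda}w(B)\Phi(B,h)=W\int_{V(\R)}\Phi(B,h)\dd B+O\big(H^{(n+1)/2}t_1^{-2}\big).
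\]

\proof
Let $q$ be an integer such that $w$ is periodic modulo $q\Lambda$. Apply the Poisson summation formula to each coset of $q\Lambda$, in the variable $B_h$. The zero frequency gives the main term.

By Definition \ref{reduced}, the coordinates of $B_h$ differ from the coordinates $b_{ij}/(t_it_j)$ in a reduced basis by a linear map which is bounded and has bounded inverse. Hence every nonzero vector of the dual lattice has length $\gg t_1^2$. By Remark \ref{properties} the Fourier transform of $\Phi$ in the variable $B_h$ decreases rapidly, uniformly in $h$ and $H$. So its absolute values at the nonzero frequencies have sum $O(t_1^{-2})$. The reciprocal of the covolume of the lattice is $O(H^{(n+1)/2})$.
\qed

\para{Lemma}\label{volume}
\emph{There is a function $\beta(\epsilon)$, independent of $H$ and tending to zero with $\epsilon$, such that}
\[
\int_{Y}\int_{V(\R)}\Phi(B,h)\dd B\dd h\ \leq\ H^n\Big(|c|\,2^{-g}\int_{\R^n}\chi+\beta(\epsilon)\Big).
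\]

\proof
Apply Lemma \ref{integration} to $\Phi'(\,\cdot\,,h)$ and integrate over $h$. Let $\rho$ run over the $m$ cosets of the image of $\SO(\R)$ in $\rG(\R)$. By \ref{groups} and Remark \ref{properties},
\[
\int_{\SO(\R)\backslash\SL_n(\R)}\int_{\rG(\R)}\Phi'(B\cdot\gamma,h)\dd\gamma\dd h=\frac1m\sum_\rho\int_{\SL_n(\R)}\Phi'(B\cdot\rho,h)\dd h .
\]
By \eqref{upper} this is at most $\chi(\pi(B)/H)\mathbb I_{\rm sol}(B)$. By \eqref{euler} the contribution of $\Phi'$ is at most $|c|\,2^{-g}\int\chi(f/H)\dd f$.

The contribution of $\Phi''$ is
\[
H^{(n+1)/2}\int_Y\int_{V(\R)}\Psi(A_h,B)\,\kappa\big(\Delta(A_h,B)/\epsilon\big)\dd B\dd h .
\]
Let $\delta>0$. By Lemma \ref{measure} the part with $|\alpha_{n-1}|<\delta$ is $O(\delta H^n)$, uniformly in $\epsilon$. On the remaining part $A_h$ lies in a compact set of matrices $A$ of rank at least $n-1$, which does not depend on $H$. For such an $A$ the polynomial $\Delta(A,\cdot\,)$ is nonzero, as is seen by diagonalizing $A$ and taking $B$ diagonal. Hence the inner integral tends to zero with $\epsilon$, uniformly on the compact set. As $Y$ has measure $O(H^{(n-1)/2})$ and $\delta$ is arbitrary, the lemma follows.
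\qed

\para{Proposition}\label{count}
(Orbit count)\\
\emph{Let $\Omega\subset\R^n$ be compact, and let $U$ be as in Definition \ref{conditions}. Then}
\begin{equation}\label{countbound}
\limsup_{H\to\infty}\ H^{-n}\sum_{f\in\cA_\reg(\Z)\cap H\Omega}s_U(f)\ \leq\ 2m\,\Vol(\Omega)\prod_p\mu(U_p).
\end{equation}

\proof
By Propositions \ref{two} and \ref{one} the region $t_1<H^\eta$ contributes $o(H^n)$ to the integral of $\Theta$. On the region $t_1\geq H^\eta$ drop the condition of irreducibility and apply Lemma \ref{poisson}. By Lemma \ref{measure} the error terms above $Y$ integrate to $O(H^{n-2\eta})$. The main term is nonnegative and invariant under $\SO(\R)$, so Lemma \ref{volume} gives
\[
\limsup_{H\to\infty}H^{-n}\int_{\Gamma\backslash\SL_n(\R)}\Theta(h)\dd h\ \leq\ \Vol(\Gamma\backslash\SO(\R))\,W\Big(|c|\,2^{-g}\int\chi+\beta(\epsilon)\Big).
\]

Combine this with Proposition \ref{unfold} and \eqref{pmass}. Let $\epsilon$ tend to zero, then let $\int\chi$ tend to $\Vol(\Omega)$, and finally let $S$ exhaust the primes. The factors $|c|_v|2|_v^{-g}$ cancel by the product formula. By \eqref{tamagawa}, the inequality \eqref{countbound} holds with $s_U(f)/\#J_f[2](\Q)$ in place of $s_U(f)$.

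It remains to show that the polynomials with $J_f[2](\Q)\neq0$ contribute $o(H^n)$. The module $J_f[2]$ consists of the subsets of even size of the set of roots, taken modulo complements if $n$ is even. A cycle of length $2g+1$ fixes no nonzero element of it. So such an $f$ has no irreducible factor of degree $2g+1$ modulo any prime. This condition on $\pi(B)$ defines a local condition $U'_p$ of mass at most $1-1/(2n)$.

Impose $U'_p$ at the first $k$ primes and the trivial condition elsewhere. Since $\#J_f[2](\Q)\leq4^g$, the weighted inequality bounds the upper limit of the normalized contribution in question by $4^g\cdot2m\,\Vol(\Omega)(1-1/(2n))^k$. This tends to zero as $k$ grows.
\qed

\subsection{The average rank}

\para{Proposition}\label{average}
(Selmer groups ordered by the naive height)\\
\emph{Let $\Omega\subset\R^n$ be a compact set of positive volume whose boundary is a null set, for instance $[-1,1]^n$. Let $\mathcal F(H)$ be the set of $f$ in $\cA_\reg(\Z)\cap H\Omega$ which lie in a fixed residue class modulo an integer $q\geq1$. Then}
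\[
\limsup_{H\to\infty}\ \frac1{\#\mathcal F(H)}\sum_{f\in\mathcal F(H)}\#\Sel_2(J_f)\ \leq\ \begin{cases}3&\text{\emph{if $n$ is odd,}}\\ 6&\text{\emph{if $n$ is even.}}\end{cases}
\]
\emph{The corresponding average of the rank of $J_f(\Q)$ is at most $3/2$ and $5/2$ respectively.}

\proof
Let $U_p$ consist of the soluble $B$ such that $\pi(B)$ lies in the $p$-adic closure of the residue class. Then $\prod_p\mu(U_p)=q^{-n}$, while $\#\mathcal F(H)$ is asymptotic to $q^{-n}\Vol(\Omega)H^n$. By Proposition \ref{param}(ii),
\[
\#\Sel_2(J_f)\leq m+s_U(f)
\]
for $f$ in $\mathcal F(H)$. By Proposition \ref{count} the average of the right hand side is at most $3m$.

The rank $r$ satisfies $2^r\leq\#\Sel_2(J_f)$. The bounds for its average follow from the inequalities $2r\leq2^r$ and $4(r-1)\leq2^r$, which hold for all integers $r\geq0$.
\qed

\subsection{Curves with one rational point}

\para{Definition}
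From now on $n=2g+1$. For $f$ in $\cA_\reg(\Z_2)$ embed $C_f$ in $J_f$ by sending $\infty$ to zero. In suitable coordinates the logarithm is a surjection $J_f(\Q_2)\to\Z_2^g$. It induces a surjection
\[
\sigma:\ J_f(\Q_2)/2J_f(\Q_2)\longrightarrow\mathbb F_2^g .
\]
For each point of $C_f(\Q_2)$ of infinite order, scale its logarithm to a primitive vector and reduce modulo $2$. Let $R_f\subset\mathbb F_2^g-\{0\}$ be the set so obtained. It is denoted by $\rho\log(C_f(\Q_2))$ in \cite{PS}.

\para{Proposition}\label{ps}
(Poonen--Stoll)
\begin{enumerate}
\item[(i)] \emph{Let $f$ be in $\cA_\reg(\Z)$. If $\sigma$ maps the localization of no nonzero element of $\Sel_2(J_f)$ into $R_f\cup\{0\}$, then $C_f(\Q)$ consists of torsion points of odd order.}
\item[(ii)] \emph{There is a closed null set $Z\subset\cA(\Z_2)$, containing the discriminant locus, with the following property. Outside $Z$ the only torsion points on $C_f(\Q_2)$ are Weierstrass points, and in suitable local trivializations $J_f(\Q_2)/2J_f(\Q_2)$, $\sigma$ and $R_f$ are locally constant.}
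\item[(iii)] \emph{The integral of $\#R_f$ over $\cA(\Z_2)$ is at most $6g+9$.}
\item[(iv)] \emph{If $g\geq3$, then $1+\#R_f<2^{g-1}$ on a nonempty open subset of the complement of $Z$.}
\end{enumerate}

\proof
See \cite{PS}: Corollary 6.3 for (i), \S8 for (ii), \S5 and \S9 for (iii), and \S10 for (iv). None of these statements involves an ordering of the curves over $\Q$.
\qed

\para{Proposition}\label{points}
(Rational points)\\
\emph{Order $\cA_\reg(\Z)$ by the naive height. The polynomials with $C_f(\Q)=\{\infty\}$ have lower density at least $1-(12g+20)2^{-g}$. Their lower density is positive if $g\geq3$.}

\proof
The deduction follows \cite{PS}, with Proposition \ref{count} in place of the equidistribution theorem of \cite{BG}.

Let $U_2$ consist of the soluble $B$ with $f=\pi(B)$ in $\cA_\reg(\Z_2)$ such that either $f$ is in $Z$, or $\sigma$ maps the class of $B$ into $R_f\cup\{0\}$. The class of $B$ and the Kummer map both arise from torsors under the finite \'etale group scheme $J_f[2]$, so they are locally constant in families. By Proposition \ref{ps}(ii) the set $U_2$ is therefore a local condition, and
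\[
\mu(U_2)=2^{-g}\int_{\cA(\Z_2)}(1+\#R_f)\dd f\leq(6g+10)2^{-g}.
\]
Take $U_p$ trivial for odd $p$. By Proposition \ref{count}, with $m=1$, the polynomials with $s_U(f)>0$ have upper density at most $(12g+20)2^{-g}$. The polynomials in $Z$ have density zero, since $Z$ is compact and null.

For every other $f$ the hypothesis of Proposition \ref{ps}(i) holds, because the nonzero Selmer elements correspond to irreducible orbits. Then each rational point is a Weierstrass point of odd order, hence equals $\infty$.

If $g\geq3$, restrict $U_2$ to a residue class modulo a power of $2$ which is contained in the open set of Proposition \ref{ps}(iv) and on which $\#R_f$ is constant. Within this class the polynomials with $s_U(f)>0$ have relative upper density at most $2^{1-g}(1+\#R_f)<1$.
\qed

\section*{List of symbols}
\addcontentsline{toc}{section}{List of symbols}

\noindent
\begin{tabular}{p{95pt}p{290pt}l}
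$\SO,\ \rG,\ \Gamma,\ m$ & the special orthogonal group, its adjoint group, its integral points and the order of its center & \ref{groups}\\
$\Lambda$ & a lattice meeting every Selmer orbit & \ref{param}\\
$U_p,\ \mu,\ s_U(f)$ & a local condition, its mass and the number of orbits & \ref{conditions}\\
$\Phi,\ \Phi',\ \Phi''$ & the archimedean test function and its two parts & \ref{arch}\\
$w,\ w_p$ & the nonarchimedean weights & \ref{weights}\\
$\Theta$ & the kernel function & \ref{unfold}\\
$Y,\ \alpha_i$ & the region where $A_h$ is bounded, and the eigenvalues of $A_h$ & \ref{measure}\\
$t_i,\ \cN(t)$ & the successive minima and the trivial bound for the kernel & \ref{reduced}
\end{tabular}

\end{document}
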